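# Large deviations of LQG₀₊ geodesics and the 3-Weil–Petersson class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a large deviation principle (LDP), as $\gamma\to0+$, for the geodesic between two points in the $\gamma$-Liouville quantum gravity (LQG) metric. The rate of an arc is the least Dirichlet energy of a conformal factor that makes it a shortest path. This is the counterpart of the Loewner energy of $\mathrm{SLE}_{0+}$. We also determine the arcs of finite rate: they are exactly the rectifiable arcs whose unit tangent lies in $W^{1/3,3}$. Thus the Weil–Petersson class of SLE theory is replaced by the strictly larger class with exponent three.

The LDP follows from exponential tightness and escape estimates that are uniform in $\gamma$, together with exponentially good approximations of the metric. The description of the finite-energy arcs rests on a regularity estimate for shortest paths and a matching barrier construction.

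## 1 Introduction

Liouville quantum gravity is a model of random surfaces built from a Gaussian free field (GFF) $h$ and a parameter $\gamma\in(0,2)$. Its distance function was constructed in [DDDF20, GM21a]. Formally, the length element is $e^{\xi h}|dz|$, where $\xi=\gamma/d_\gamma$ and $d_\gamma$ is the dimension of the surface [DG20]. The geodesics form a natural family of random simple curves, whose law is poorly understood. They are fractal [FG22], and they are not Schramm–Loewner evolutions (SLEs) [MQ20].

For $\mathrm{SLE}_\kappa$, the limit $\kappa\to0+$ has been very informative. Its large deviations are governed by the Loewner energy [Wan19a, PW24, Gus23], which for loops is finite exactly on Weil–Petersson quasicircles [Wan19b]. Abuzaid and Peltola [AP25] obtained the LDP for full chordal and radial curves by combining exponential tightness with escape estimates uniform in $\kappa$. Further variants are treated in [AHP26, CHW26]. It is natural to ask what plays the role of the Loewner energy for LQG geodesics, and for which curves it is finite.

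The known results do not answer these questions. Kavvadias [Kav25] proved that the LQG metric converges in probability to the Euclidean metric as $\gamma\to0+$. Lacoin, Rhodes and Vargas [LRV22] proved an LDP for the Liouville field, in a topology of distributions that does not control distances. The tail bounds of [DDDF20, DFG+20] concern a fixed $\gamma$. To our knowledge, no LDP for the geodesics has been established.

We answer both questions.

- We prove an LDP for LQG geodesics in the space of simple arcs (Theorem 1.2), by way of an LDP for the metric (Theorem 3.1).
- We characterize the arcs of finite energy (Theorem 1.3), and deduce that the cost of a transversal displacement is cubic (Corollary 1.4).

### 1.1 Prelude: How is an LDP transported?

**Definition 1.1.** Random variables $(Y^\gamma)_{\gamma>0}$ in a metric space satisfy an *LDP with good rate function* $I$ if the sets $\{I\le M\}$, $M<\infty$, are compact and
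$$\liminf_{\gamma\to0+}\gamma^2\log\mathbb P[Y^\gamma\in G]\ge-\inf_G I,\qquad \limsup_{\gamma\to0+}\gamma^2\log\mathbb P[Y^\gamma\in F]\le-\inf_F I$$
for all open $G$ and closed $F$.

The map from the field to the metric is discontinuous and depends on $\gamma$, so the contraction principle does not apply. We use the following substitute. Results quoted from the literature are labelled by letters.

**Lemma A** ([DZ98, Theorem 4.2.23], applied to a Gaussian sequence). *Let $X_1,X_2,\dots$ be independent standard Gaussians, and suppose $\gamma/\xi\to2$. Let $(\mathcal Y,\mathbf d)$ be a separable metric space. Let $f_n:\mathbb R^n\to\mathcal Y$ be continuous, with $f_n(t_1,\dots,t_n)\to f(t)$ uniformly on bounded subsets of $\ell^2$. If for every $\tau>0$,*
$$\lim_{n\to\infty}\limsup_{\gamma\to0+}\gamma^2\log\mathbb P\big[\mathbf d\big(Y^\gamma,f_n(\xi X_1,\dots,\xi X_n)\big)>\tau\big]=-\infty,$$
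*then $(Y^\gamma)$ satisfies an LDP with good rate function $y\mapsto\inf\{2\|t\|_{\ell^2}^2: f(t)=y\}$.*

### 1.2 Large deviations for LQG geodesics

Let $\mathcal X$ be the space of simple arcs in $\mathbb C$ from $0$ to $1$, with the uniform distance modulo increasing reparameterization. Let $\eta^\gamma\in\mathcal X$ be the geodesic from $0$ to $1$ in the $\gamma$-LQG metric of a whole-plane GFF.

For $\varphi:\mathbb C\to\mathbb R$, put
$$\mathcal D(\varphi):=\frac1\pi\int_{\mathbb C}|\nabla\varphi|^2,\qquad d_\varphi(x,y):=\inf_{P:x\to y}\int_Pe^{\varphi}\,|dz|.$$
We use the second formula for bounded continuous $\varphi$. Proposition 2.4 extends it by continuity to all $\varphi$ with $\mathcal D(\varphi)<\infty$. The *geodesic energy* of $\eta\in\mathcal X$ is
$$I(\eta):=\inf\{\mathcal D(\varphi):\ \eta\text{ is a shortest path from $0$ to $1$ for }d_\varphi\},\qquad\inf\emptyset=+\infty.\tag{1.1}$$

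**Theorem 1.2.** *The geodesics $(\eta^\gamma)_{\gamma>0}$ satisfy an LDP on $\mathcal X$ with good rate function $I$. The infimum in (1.1) is attained when it is finite.*

Formula (1.1) parallels the flow-line identity of Viklund and Wang [VW20], which relates $\mathcal D(\varphi)$ to the Loewner energy of a flow line of $e^{\mathrm i\varphi}$.

Our strategy comes from [AP25]. We confine the random object, up to exponentially small probability, to a compact set on which it depends regularly on the Gaussian input. An escape estimate with uniform constants deals with the unbounded domain. Here the object to confine is the normalized length measure of the geodesic, because this measure is the gradient of the log-distance with respect to the field.

| Input | Tool | Output |
|---|---|---|
| Moments for fixed $\gamma$ | Concentration, chaining, escape estimate | Exponential tightness (Proposition 3.2) |
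| Exponential tightness | Compactness of length measures | Approximation by smooth metrics (Proposition 3.3) |
| Approximation | Lemma A | LDP for the metric (Theorem 3.1) |
| LDP for the metric | Perturbation to a unique geodesic | Theorem 1.2 |

The first step is a self-improving estimate. Bootstrapping of concentration bounds also underlies the tightness proof in [DDDF20].

### 1.3 Curves of finite energy

For a curve parameterized by arclength, set
$$W(\eta):=\iint\frac{|\eta'(s)-\eta'(t)|^3}{|s-t|^2}\,ds\,dt,$$
and set $W(\eta)=\infty$ if $\eta$ is not locally rectifiable. The curve is *$K$-chord-arc* if $|s-t|\le K|\eta(s)-\eta(t)|$ for all $s,t$.

**Theorem 1.3.** *An arc $\eta\in\mathcal X$ has $I(\eta)<\infty$ if and only if $W(\eta)<\infty$. Moreover:*

1. *If $I(\eta)\le M$, then $\eta$ is $C_M$-chord-arc and $W(\eta)\le C_M\,I(\eta)$.*
2. *If $\eta$ is a subarc of a $K$-chord-arc curve $\tilde\eta:\mathbb R\to\mathbb C$, then $I(\eta)\le C_K\,W(\tilde\eta)$.*

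With a square in place of the cube, finiteness of $W$ is Bishop's description of Weil–Petersson curves [Bis20]. The cubic condition is the arc version of the case $p=3$ of the $p$-Weil–Petersson curves [WM23]. It excludes corners, but it is strictly weaker than the quadratic condition. For example, let $\chi$ be a small smooth bump supported in $(1,2)$. The tangent angle $\sum_{k\ge1} k^{-1/2}\chi(2^ks)$ satisfies the cubic condition and not the quadratic one.

**Corollary 1.4.** *There are $c,C>0$ such that for all $v\in(0,1]$, every limit point of*
$$\gamma^2\log\mathbb P\big[\max|\operatorname{Im}\eta^\gamma|>v\big],\qquad\gamma\to0+,$$
*lies in $[-Cv^3,-cv^3]$.*

Cubic tails are known for directed minimizing curves in a Brownian potential [OPW25, DEP25]. We do not use those results.

## 2 Preliminaries

We write $B(z,r)$ for an open disc and $B_R$ for the closed disc of radius $R$ about $0$. The uniform probability measure on the segment $[x,y]$ is $\nu_{xy}$, and $\nu:=\nu_{01}$. We put $(\varphi,\mu):=\int\varphi\,d\mu$. Constants in $\lesssim$ and $\asymp$ are universal unless a dependence is indicated.

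### 2.1 Topological spaces

- **Functions.** Let $\mathcal H$ be the Hilbert space of functions of finite Dirichlet energy modulo constants, with $\|\varphi\|^2=\mathcal D(\varphi)/2$. Let $\mathcal C\subset\mathcal H$ consist of the continuous functions that are constant outside a compact set. The smooth functions in $\mathcal C$ form a dense subspace $\mathcal S$. We fix additive constants by $(\varphi,\nu)=0$. Another choice multiplies $d_\varphi$ by a constant and does not change its geodesics.

- **Measures.** For a compactly supported signed measure $\rho$ of total mass zero, let $\|\rho\|_*$ be its norm as a functional on $\mathcal S$. By mollification, $|(\varphi,\rho)|\le\|\varphi\|\|\rho\|_*$ for $\varphi\in\mathcal C$. For $A\ge2$, let $\mathfrak M(A)$ be the set of probability measures $\mu$ on $B_A$ with $\mu(B(z,r))\le Ar^{1/2}$ for all $z,r$. Note that $\nu\in\mathfrak M(2)$.

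The second item below is a form of the Trudinger–Adams trace inequality.

**Lemma 2.1.**

1. *We have $\|\mu-\nu\|_*^2\lesssim\log A$ for $\mu\in\mathfrak M(A)$, and $\mathfrak M(A)$ is compact for $\|\cdot\|_*$.*
2. *If $\varphi\in\mathcal C$, $\|\varphi\|\le M$ and $\mu\in\mathfrak M(A)$, then $\mu\{|\varphi|>t\}\le2Ae^{-ct^2/M^2}$ for $t>0$.*
3. *If $\varphi_k\in\mathcal C$ tend weakly to zero in $\mathcal H$, then $\sup_{\mu\in\mathfrak M(A)}\int e^{|\varphi_k|}d\mu\to1$.*

*Proof.* (1) Let $\chi$ be a smooth radial bump supported in the unit disc, and $\chi_r=\chi(\cdot/r)$. By Plancherel's theorem,
$$\|\rho\|_*^2=c\int|\hat\rho(\omega)|^2|\omega|^{-2}d\omega=c'\int_0^\infty\|\rho*\chi_r\|_{L^2}^2\,\frac{dr}{r^3}.$$
If $\rho$ is a difference of two elements of $\mathfrak M(A)$, then
$$\|\rho*\chi_r\|_{L^1}\lesssim r^2\min(1,A/r),\qquad\|\rho*\chi_r\|_{L^\infty}\lesssim\min(Ar^{1/2},1,A/r).$$
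The last integrand is therefore $\lesssim r^{-1}\min(Ar^{1/2},1,A^2/r^2)$, whose integral is $\lesssim\log A$. The set $\mathfrak M(A)$ is compact for weak convergence of measures. By dominated convergence in the same formula, weak convergence within $\mathfrak M(A)$ implies convergence in $\|\cdot\|_*$.

(2) Suppose $E=\{\varphi>t\}$ has $\mu(E)=m>0$. Then $\mu(\cdot\,|E)\in\mathfrak M(A/m)$, so item (1) gives $t\lesssim M\sqrt{\log(A/m)}$. The same applies to $-\varphi$.

(3) For fixed $m\in(0,1)$, compactness gives $(\varphi_k,\mu')\to0$ uniformly over $\mu'\in\mathfrak M(A/m)$. Conditioning as in (2), we get $\sup_\mu\mu\{|\varphi_k|>t\}\to0$ for every $t>0$. Item (2) supplies uniform integrability. ∎

For $R\ge2$ and distinct $x,y\in B_R$, we have $\nu_{xy}\in\mathfrak M(2R^2/|x-y|)$. Hence
$$\|\nu_{xy}-\nu\|_*^2\lesssim\log\big(2R^2/|x-y|\big).\tag{2.1}$$

- **Metrics.** Let $\mathfrak D$ be the set of geodesic metrics on $\mathbb C$ that induce the Euclidean topology and are proper, meaning that closed balls are compact. We give it the topology of locally uniform convergence on $\mathbb C^2$. A *geodesic* always means a shortest path. Its *length measure* is the image of Lebesgue measure under its constant-speed parameterization by $[0,1]$. For bounded continuous $f$, the metric $e^f\cdot D\in\mathfrak D$ is obtained by weighting $D$-length by $e^f$. If $\mu$ is the length measure of a $D$-geodesic from $x$ to $y$, then
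$$(e^f\cdot D)(x,y)\le D(x,y)\int e^f\,d\mu.\tag{2.2}$$

**Lemma 2.2.** *Suppose $D_k\in\mathfrak D$ converge locally uniformly to a proper metric $D$ inducing the Euclidean topology. Then $D\in\mathfrak D$, and for all $x,y$:*

1. *any sequence of constant-speed $D_k$-geodesics from $x$ to $y$ has a subsequence converging uniformly to a $D$-geodesic;*
2. *$(e^f\cdot D_k)(x,y)\to(e^f\cdot D)(x,y)$ for every $f\in\mathcal C$.*

The proof is in Appendix A.

- **Curves.** For a unit-speed curve $\eta$ and $J=[s,t]$, let $e(J)$ be the mean of $\eta'$ on $J$, and put
$$\beta(J)^2:=\frac1{|J|}\int_J|\eta'-e(J)|^2=1-\frac{|\eta(t)-\eta(s)|^2}{(t-s)^2}.$$

**Lemma 2.3.**

1. *We have $\beta(J)^3\le W(\eta|_J)$ and $W(\eta)\asymp\iint_{s<t}\beta([s,t])^3\,(t-s)^{-2}\,ds\,dt$.*
2. *A simple arc with $W<\infty$ is a subarc of a chord-arc curve $\tilde\eta:\mathbb R\to\mathbb C$ with $W(\tilde\eta)<\infty$.*

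Item (1) is the usual description of a Besov norm by local oscillations [Dor85]. We prove both items in Appendix B.

### 2.2 Metrics of finite energy

The estimate (2.4) below is in the spirit of the theory of strong $A_\infty$ weights [DS90].

**Proposition 2.4.** *The map $\varphi\mapsto d_\varphi$ extends from $\mathcal C$ to an injection $\mathcal H\to\mathfrak D$ with the following properties.*

1. *If $\varphi_k\to\varphi$ weakly, then $d_{\varphi_k}\to d_\varphi$.*
2. *We have $d_{\varphi+f}=e^f\cdot d_\varphi$ for $f\in\mathcal C$.*
3. *If $\varphi\in\mathcal C$ and $\|\varphi\|\le M$, then all $d_\varphi$-geodesics are $K_M$-chord-arc.*

*Proof.* Let $\varphi\in\mathcal C$ with $\|\varphi\|\le M$. Constants may depend on $M$.

**Bounds.** Lemma 2.1(2) gives $d_\varphi(0,1)\le\int e^\varphi d\nu\lesssim1$. Conversely, on any path from $0$ to $1$, let $z_r$ be the first point of modulus $r$. For uniform $r\in[0,1]$, the law $\mu$ of $z_r$ belongs to $\mathfrak M(2)$. The weighted length of the path is thus at least $\int e^\varphi d\mu\ge e^{(\varphi,\mu)}\gtrsim1$.

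The function $\varphi^{xy}:=\varphi(x+(y-x)\,\cdot)-(\varphi,\nu_{xy})$ has the same norm as $\varphi$, and
$$d_\varphi(x,y)=|x-y|\,e^{(\varphi,\nu_{xy})}\,d_{\varphi^{xy}}(0,1).\tag{2.3}$$
With (2.1), this gives
$$\Big(\frac{d_\varphi(x,y)}{|x-y|}\Big)^{\pm1}\lesssim\Big(\frac{2R^2}{|x-y|}\Big)^{1/100},\qquad x,y\in B_R.\tag{2.4}$$
By the lower bound, geodesics between fixed points $x\ne y$ stay in a fixed disc. The length measure of a set is at most its $d_\varphi$-diameter divided by $d_\varphi(x,y)$. So the upper bound places their length measures in $\mathfrak M(A)$, with $A=A(M,x,y)$.

A geodesic from $0$ to $1$ with length measure $\mu$ has Euclidean length $d_\varphi(0,1)\int e^{-\varphi}d\mu\lesssim1$. Applying this to $\varphi^{xy}$ proves (3).

**Extension.** Let $\varphi_k\in\mathcal C$ converge weakly. By (2.2) and Lemma 2.1(3), applied to $\varphi_l-\varphi_k$, the sequence $\log d_{\varphi_k}(x,y)$ is Cauchy. By (2.4), the metrics converge locally uniformly, and the limit satisfies (2.4). It belongs to $\mathfrak D$ by Lemma 2.2. Interlacing two sequences shows that it depends only on the weak limit. This defines the extension. Item (1) follows by a diagonal argument, and item (2) by Lemma 2.2(2).

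**Injectivity.** Identity (2.3) extends to $\mathcal H$ by continuity. As $r\to0$, we have $\varphi^{x,x+r}\to0$ weakly for each $x$, while $x\mapsto(\varphi,\nu_{x,x+r})$ tends to $\varphi$ in $L^2_{\rm loc}$. Thus $\log(d_\varphi(x,x+r)/r)\to\varphi(x)$ locally in measure. ∎

### 2.3 The free field and the LQG metric

Put $\xi=\gamma/d_\gamma$ and $Q=2/\gamma+\gamma/2$.

**Lemma B.** *For $\gamma\in(0,2)$, the LQG metric $D_h$ is a measurable function of the field, defined up to a deterministic factor. For a whole-plane GFF $h$, it has the following properties.*

1. *Almost surely $D_h\in\mathfrak D$, and $D_{h+f}=e^{\xi f}\cdot D_h$ for all bounded continuous $f$ simultaneously* [GM21a, DFG+20].
2. *For fixed $a\in\mathbb C\setminus\{0\}$ and $b\in\mathbb C$, almost surely $D_h(a\cdot+b,a\cdot+b)=|a|^{\xi Q}D_{h(a\cdot+b)}$* [GM21a, GM21b].
3. *Two fixed points are almost surely joined by a unique geodesic* [MQ20].
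4. *If $h$ has mean zero on the unit circle, then $\mathbb E[D_h(0,1)^p]<\infty$ for all real $p<4d_\gamma/\gamma^2$* [DFG+20, Theorems 1.8 and 1.10].
5. *For small $\gamma$, we have $2\le d_\gamma\le2+\sqrt2\gamma+\gamma^2/2$* [DG20, Theorem 1.2]. *In particular, $\gamma/\xi\to2$ and $\xi Q\to1$.*

Fix an orthonormal basis $(e_i)$ of $\mathcal H$ contained in $\mathcal S$, and write $h=\sum_iX_ie_i$. Then $(h,\nu)=0$ and $\operatorname{Var}(h,\mu)=\|\mu-\nu\|_*^2$. This normalization differs from that of item (4) by a Gaussian constant, so the same moments are finite by Hölder's inequality. We write $D=D_h$ and fix the deterministic factor by
$$\mathbb E\log D(0,1)=0.$$

The field $h^{xy}:=h(x+(y-x)\,\cdot)-(h,\nu_{xy})$ has the law of $h$, and
$$D(x,y)=|x-y|^{\xi Q}\,e^{\xi(h,\nu_{xy})}\,D_{h^{xy}}(0,1).\tag{2.5}$$
Let $\mu_{xy}$ be the length measure of the geodesic from $x$ to $y$. It is the image of a copy of $\mu_{01}$ under a similarity.

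## 3 Exponential tightness and the LDP for the metric

### 3.1 The LDP for the metric

**Theorem 3.1.** *The metrics $D$ satisfy an LDP on $\mathfrak D$ with good rate function $\mathcal J$, where $\mathcal J(d_\varphi)=\mathcal D(\varphi)$ for $\varphi\in\mathcal H$ and $\mathcal J=\infty$ elsewhere.*

We deduce this from two propositions. Define
$$\mathsf H_R:=\sup_{x,y\in B_R}\frac{D(x,y)}{|x-y|^{1/2}},\qquad\mathsf H:=\sup_{R\in\{2,4,8,\dots\}}\frac{\mathsf H_R}R,\qquad\varphi_n:=\xi\sum_{i\le n}X_ie_i.$$

**Proposition 3.2** (Exponential tightness and escape estimate). *There are $c,C>0$ such that for all small $\gamma$ and all $A\ge C$,*
$$\mathbb P[\mathsf H>A]\le(C/A)^{c/\gamma^2},\qquad\mathbb P[\mu_{01}\notin\mathfrak M(A)]\le(C/A)^{c/\gamma^2}.$$
*Moreover, $\mathbb E[(\log D(0,1))^2]\le C\gamma^2$.*

Let $\mathbf d$ metrize locally uniform convergence on $C(\mathbb C^2)$.

**Proposition 3.3.** *For every $\tau>0$,*
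$$\lim_{n\to\infty}\limsup_{\gamma\to0+}\gamma^2\log\mathbb P[\mathbf d(D,d_{\varphi_n})>\tau]=-\infty.$$

*Proof of Theorem 3.1.* Let $\Pi_n$ be the projection onto the span of $e_1,\dots,e_n$. If $\psi_k\to\psi$ weakly and $n_k\to\infty$, then also $\Pi_{n_k}\psi_k\to\psi$ weakly. By Proposition 2.4(1) and weak compactness, $\mathbf d(d_{\Pi_n\psi},d_\psi)\to0$ uniformly on bounded subsets of $\mathcal H$. Lemma A and Proposition 3.3 now give the LDP in $C(\mathbb C^2)$, with rate $\mathcal J$ by injectivity. It restricts to $\mathfrak D$, which contains $\{\mathcal J<\infty\}$ and almost surely contains $D$. ∎

### 3.2 Gaussian concentration along a geodesic

Let $Z$ be a standard Gaussian, independent of everything else.

**Lemma C** (Maurey–Pisier [Pis86, Theorem 2.2]). *If $X$ is a standard Gaussian vector, $g$ is Lipschitz, and $\Phi\ge0$ is convex, then*
$$\mathbb E\,\Phi\big(g(X)-\mathbb Eg(X)\big)\le\mathbb E\,\Phi\big(\tfrac\pi2|\nabla g(X)|Z\big).$$

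**Lemma 3.4.** *Fix $x\ne y$ and $n\ge0$. Put $G=\log D(x,y)$, $\mathcal F_n=\sigma(X_1,\dots,X_n)$ and $V_n^2=\sum_{i>n}(e_i,\mu_{xy})^2$. For convex $\Phi:\mathbb R\to[0,\infty)$,*
$$\mathbb E\,\Phi\big(G-\mathbb E[G|\mathcal F_n]\big)\le\mathbb E\,\Phi\big(\tfrac\pi2\xi V_nZ\big).$$

*Proof.* For $m>n$, condition on $\mathcal G_m=\sigma(X_i:i\le n\text{ or }i>m)$. By Lemma B(1), $G=g(X)$ for a Lipschitz function $g$ of $X=(X_{n+1},\dots,X_m)$. By (2.2),
$$g(X+t)-g(X)\le\log\int\exp\Big(\xi\sum_{n<i\le m}t_ie_i\Big)d\mu_{xy},$$
with equality at $t=0$. Since $g$ is almost surely differentiable at $X$, we get $\partial_ig(X)=\xi(e_i,\mu_{xy})$. Thus $|\nabla g(X)|\le\xi V_n$.

The function $a\mapsto\mathbb E\Phi(aZ)$ is nondecreasing for $a\ge0$. So Lemma C gives the claim with $\mathcal G_m$ in place of $\mathcal F_n$. Finally, $\mathbb E[G|\mathcal G_m]\to\mathbb E[G|\mathcal F_n]$ in $L^1$, as one sees by approximating $G$ by functions of finitely many coordinates. Fatou's lemma concludes the proof. ∎

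### 3.3 Proof of exponential tightness

*Proof of Proposition 3.2.* Let $q=\theta/\xi^2$, where $\theta\in(0,1/2)$ is a small universal constant fixed below. Take $\gamma$ so small that $q\ge400$. Write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$. By Lemma B(4),
$$N:=\max\big(\|D(0,1)\|_q,\ \|D(0,1)^{-1}\|_q\big)\in[1,\infty).$$
We bound all relevant quantities by powers of $N$, and then bound $N$ itself.

By (2.1), $\|e^{\pm\xi(h,\nu_{xy})}\|_q\le(2R^2/|x-y|)^{C\theta}$ for $x,y\in B_R$. For small $\theta$ and $\gamma$, identity (2.5) and Hölder's inequality yield
$$\Big\|\Big(\frac{D(x,y)}{|x-y|}\Big)^{\pm1}\Big\|_{q/2}\le N\Big(\frac{2R^2}{|x-y|}\Big)^{1/100}.\tag{3.1}$$

**Hölder bound.** Let $M_k$ be the largest $D$-distance between neighbours in the grid $R2^{-k}\mathbb Z^2\cap[-R,R]^2$. There are $O(4^k)$ such pairs, so (3.1) gives
$$\|M_k\|_{q/2}\lesssim 2^{4k/q}\,N\,R^{1.01}\,2^{-0.99k}.$$
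Dyadic chaining gives $\mathsf H_R\lesssim\sum_{k\ge0}(R2^{-k})^{-1/2}M_k$. Therefore
$$\|\mathsf H_R\|_{q/2}\lesssim NR^{0.51},\qquad\|\mathsf H\|_{q/2}\lesssim N.\tag{3.2}$$

**Escape estimate.** Let $\mathsf R=\max|\eta^\gamma|$. For $R\ge2$, take a $1/R$-dense set $\mathcal N\subset\partial B_R$ with $O(R^2)$ points. If $\mathsf R\ge R$, then some point of $\partial B_R$ is within $D$-distance $D(0,1)$ of $0$. In that case
$$Y:=\big(D(0,1)+\mathsf H_RR^{-1/2}\big)\max_{y\in\mathcal N}D(0,y)^{-1}\ge1.$$
By (3.1) and (3.2),
$$\|Y\|_{q/4}\lesssim NR^{0.01}\cdot R^{4/q}NR^{-0.99}\le N^2R^{-0.9}.$$
Hence $\mathbb P[\mathsf R\ge R]\le(CN^2R^{-0.9})^{q/4}$. Integrating this tail gives
$$\|\mathsf R\|_{q/8}\lesssim N^3.\tag{3.3}$$

**The length measure.** Choose a dyadic $R\ge2$ with $\mathsf R\le R\le2\mathsf R$. Then $\mu_{01}(B(z,r))\le\mathsf H_R(2r)^{1/2}/D(0,1)$. Since $\mathsf H\ge D(0,1)/2$, we obtain
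$$\mu_{01}\in\mathfrak M(\mathsf A),\qquad\mathsf A:=\frac{4\,\mathsf R\,\mathsf H}{D(0,1)}\ge2\mathsf R,\qquad\|\mathsf A\|_{q/11}\lesssim N^5.\tag{3.4}$$
The last bound follows from (3.2), (3.3) and Hölder's inequality.

**Closing the estimate.** Apply Lemma 3.4 with $(x,y)=(0,1)$, $n=0$ and $\Phi(u)=e^{\pm qu}$. By Lemma 2.1(1), $V_0^2=\|\mu_{01}-\nu\|_*^2\lesssim\log\mathsf A$. So for a universal $C_0$,
$$N^q\le\mathbb E\exp\big(\tfrac{\pi^2}8q^2\xi^2V_0^2\big)\le\mathbb E\,\mathsf A^{C_0\theta q}.$$
Fix $\theta$ small enough that also $C_0\theta\le1/11$. Then (3.4) gives $N^{11}\lesssim N^5$. As $N$ is finite, $N\lesssim1$.

Markov's inequality in (3.2) and (3.4) now proves the two tail bounds. Lemma 3.4 with $\Phi(u)=u^2$ gives $\mathbb E(\log D(0,1))^2\lesssim\xi^2\,\mathbb E\log\mathsf A\lesssim\gamma^2$. ∎

By (2.5), it follows that $\log D(x,y)\to\log|x-y|$ in $L^2$. With the bound on $\mathsf H$, this recovers the convergence of $D$ to the Euclidean metric in probability [Kav25].

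### 3.4 Exponentially good approximations

*Proof of Proposition 3.3.* Fix $M$. By Proposition 3.2 and the Gaussian tail of $\|\varphi_n\|$, there is $A$ such that for every $n$,
$$\limsup_{\gamma\to0+}\gamma^2\log\mathbb P[\mathsf H>A\text{ or }\|\varphi_n\|>A]\le-M.$$
Off this event, $D$ and $d_{\varphi_n}$ lie in a fixed compact subset of $C(\mathbb C^2)$, by (2.4). There, $\mathbf d(D,d_{\varphi_n})>\tau$ forces
$$|\log D(x,y)-\log d_{\varphi_n}(x,y)|>3\tau'$$
for one of finitely many pairs $x\ne y$. The pairs and $\tau'>0$ depend only on $A$ and $\tau$. Fix one pair, and use the notation of Lemma 3.4.

**The conditional mean.** The metric $e^{-\varphi_n}\cdot D$ is independent of $\mathcal F_n$. Thus $\mathbb E[G|\mathcal F_n]=g_\gamma(\varphi_n)$, where for deterministic $\psi\in\operatorname{span}(e_1,\dots,e_n)$,
$$g_\gamma(\psi):=\mathbb E\log\,(e^{\psi-\varphi_n}\cdot D)(x,y).$$
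For fixed $n$, we have $\mathbb E\sup|\varphi_n|\to0$ as $\gamma\to0+$. By Lemma 2.2(2), $(e^\psi\cdot D)(x,y)\to d_\psi(x,y)$ in probability. Its logarithm differs from $G$ by at most $\sup|\psi|$, so it is uniformly integrable. Hence $g_\gamma(\psi)\to\log d_\psi(x,y)$.

Each $g_\gamma$ is $1$-Lipschitz for the supremum norm, so this convergence is uniform on $\{\|\psi\|\le A\}$. For small $\gamma$, we therefore have $|\mathbb E[G|\mathcal F_n]-\log d_{\varphi_n}(x,y)|\le\tau'$ whenever $\|\varphi_n\|\le A$.

**The fluctuation.** Lemma 3.4 with $\Phi(u)=(|u|-\tau')_+$ and the Cauchy–Schwarz inequality give
$$\tau'\,\mathbb P\big[|G-\mathbb E[G|\mathcal F_n]|>2\tau'\big]\le\tfrac\pi2\xi\|V_0\|_2\;\mathbb P\big[\tfrac\pi2\xi V_n|Z|>\tau'\big]^{1/2}.$$
Here $\|V_0\|_2$ is bounded as $\gamma\to0+$, by Proposition 3.2 and Lemma 2.1(1). Choose $A'$ so that $\mathbb P[\mu_{xy}\notin\mathfrak M(A')]\le e^{-2M/\gamma^2}$ for small $\gamma$. The compactness in Lemma 2.1(1) gives
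$$v_n^2:=\sup_{\mu\in\mathfrak M(A')}\sum_{i>n}(e_i,\mu)^2\longrightarrow0.$$
Consequently,
$$\mathbb P\big[\tfrac\pi2\xi V_n|Z|>\tau'\big]\le e^{-2M/\gamma^2}+2\exp\Big(-\frac{2\tau'^2}{\pi^2\xi^2v_n^2}\Big)\le3e^{-2M/\gamma^2}$$
for all $n$ beyond a threshold independent of $\gamma$. For these $n$, the upper limit in the proposition is at most $-M$. ∎

## 4 Large deviations of geodesics and their energy

### 4.1 The LDP for geodesics

*Proof of Theorem 1.2.* For $D'\in\mathfrak D$, let $\Gamma(D')\subset\mathcal X$ be its set of geodesics from $0$ to $1$.

**Upper bound.** For closed $F\subset\mathcal X$, the set $\{D':\Gamma(D')\cap F\ne\emptyset\}$ is closed in $\mathfrak D$ by Lemma 2.2(1). The infimum of $\mathcal J$ on this set equals $\inf_FI$. Theorem 3.1 gives the bound.

**Lower bound.** Let $G$ be open and $\eta\in G\cap\Gamma(d_\varphi)$. Put $\psi=\min(1,\operatorname{dist}(\cdot,\eta))$. For $t>0$, weighting $d_\varphi$ by $e^{t\psi}$ preserves the length of $\eta$. It strictly increases the length of every finite-length path that leaves $\eta$. By Proposition 2.4(2),
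$$\Gamma(d_{\varphi+t\psi})=\{\eta\}.\tag{4.1}$$
The set $\{D':\Gamma(D')\subset G\}$ is open and contains $d_{\varphi+t\psi}$. Theorem 3.1 gives
$$\liminf_{\gamma\to0+}\gamma^2\log\mathbb P[\eta^\gamma\in G]\ge-\mathcal D(\varphi+t\psi).$$
Let $t\to0$, and optimize over $\varphi$ and $\eta$.

**Goodness.** Suppose $\eta_k\in\Gamma(d_{\varphi_k})$ with $\mathcal D(\varphi_k)\le M+1/k$. Along a subsequence, $\varphi_k\to\varphi$ weakly, with $\mathcal D(\varphi)\le M$. By Proposition 2.4(1) and Lemma 2.2(1), a further subsequence of $\eta_k$ converges to an element of $\Gamma(d_\varphi)$. So the level sets are compact. Taking a constant sequence $\eta_k$ shows that the infimum is attained. ∎

### 4.2 Regularity of shortest paths

**Proposition 4.1.** *If $\varphi\in\mathcal S$ and $\mathcal D(\varphi)\le M$, then every $\eta\in\Gamma(d_\varphi)$ satisfies $W(\eta)\le C_M\mathcal D(\varphi)$.*

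*Proof.* Constants may depend on $M$. Parameterize $\eta$ by Euclidean arclength on $[0,L]$. It is $K$-chord-arc with $K\lesssim1$, by Proposition 2.4(3). Put $\delta(z)=\operatorname{dist}(z,\eta)$, and for $\rho\in2^{\mathbb Z}$ define
$$g_\rho(u):=\frac1\rho\int_{B(\eta(u),2\rho)}|\nabla\varphi|^2\,(\delta/\rho)^{1/4}.$$
For a given $z$, the set of $u$ with $|\eta(u)-z|<2\rho$ has measure $\lesssim\rho$, and it is empty unless $\rho>\delta(z)/2$. Summing a geometric series, we find
$$\sum_\rho\int_0^Lg_\rho(u)\,du\lesssim\mathcal D(\varphi).\tag{4.2}$$

**A weighted trace estimate.** Let $B=B(\eta(u),2\rho)$, and let $\varphi_B$ be the mean of $\varphi$ on $B$. Let $\sigma$ be a measure on $\overline B$ with $\sigma(B(z,r))\lesssim r$ for all $z,r$. We claim that
$$\int|\varphi-\varphi_B|^2d\sigma\lesssim\rho^2g_\rho(u).\tag{4.3}$$
By the chord-arc property, $\{\delta<a\}\cap B(y,r)$ has area $\lesssim ar$ for $a\le r$. Hence $\int_{B(y,r)}\delta^{-1/4}\lesssim r^{7/4}$. Summing over dyadic annuli gives
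$$\int_B\delta(z)^{-1/4}|y-z|^{-3/2}dz\lesssim\rho^{1/4},\qquad y\in\overline B.$$
The standard bound $|\varphi(y)-\varphi_B|\lesssim\int_B|\nabla\varphi(z)|\,|y-z|^{-1}dz$ and the Cauchy–Schwarz inequality then give
$$|\varphi(y)-\varphi_B|^2\lesssim\rho^{1/4}\int_B|\nabla\varphi(z)|^2\,\delta(z)^{1/4}\,|y-z|^{-1/2}dz.$$
Since $\int|y-z|^{-1/2}d\sigma(y)\lesssim\rho^{1/2}$, this proves (4.3).

**Comparison with a chord.** Let $\mathcal I_\rho$ be the family of intervals $J\subset[0,L]$ with $\rho/2<\beta(J)|J|\le\rho$. Fix $J\in\mathcal I_\rho$, and let $c:J\to\mathbb C$ be the affine parameterization of the chord of $\eta|_J$. Its speed is $w=\sqrt{1-\beta(J)^2}\ge1/K$, and $|c-\eta|\le\beta(J)|J|\le\rho$ on $J$.

Minimality gives $\int_Je^{\varphi(\eta)}\le w\int_Je^{\varphi(c)}$. Therefore
$$(1-w)\int_Je^{\varphi(c)}\le\int_J\big(e^{\varphi(c)}-e^{\varphi(\eta)}\big)\le\int_Je^{\varphi(c)}\big(\varphi(c)-\varphi(\eta)\big).$$
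By Lemma 2.1(2), after a similarity, and Jensen's inequality, the root mean square of $e^{\varphi(c)}$ is at most a constant times its mean. As $1-w\ge\beta(J)^2/2$, we obtain
$$\beta(J)^4|J|\lesssim\int_J|\varphi(c)-\varphi(\eta)|^2.$$

Divide $J$ into intervals $J'$ with lengths in $[\rho/2,\rho]$. For any $u\in J'$, estimate (4.3) applies to the images of Lebesgue measure on $J'$ under both $c$ and $\eta$. Averaging over $u\in J'$ and summing over $J'$ bounds the last integral by $C\rho\int_Jg_\rho$. Since $\rho<2\beta(J)|J|$,
$$\beta(J)^3\lesssim\int_Jg_\rho,\qquad J\in\mathcal I_\rho.\tag{4.4}$$

**Summation over scales.** Choose $J_1\in\mathcal I_\rho$ with length at most twice the infimum of the lengths. Discard the intervals meeting it, and repeat. All lengths exceed $\rho/2$, so this yields finitely many disjoint intervals $J_j$. Every $J\in\mathcal I_\rho$ meets some $J_j$ with $|J_j|\le2|J|$. Hence
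$$\iint_{[s,t]\in\mathcal I_\rho}\frac{\beta([s,t])^3}{(t-s)^2}\,ds\,dt\le\sum_j\int_{|J_j|/2}^\infty\frac{\rho^3}{\ell^3}\,\frac{\ell+|J_j|}{\ell^2}\,d\ell\lesssim\sum_j\beta(J_j)^3\lesssim\int_0^Lg_\rho,$$
where the last step uses (4.4). Sum over $\rho$, and apply (4.2) and Lemma 2.3(1). ∎

### 4.3 Making a curve a shortest path

For the converse, we surround a wiggle of length $r$ and angle $b$ by a barrier of height $b^2$, rising over a width $br$. Such a barrier has Dirichlet energy of order $b^3$.

**Proposition 4.2.** *Let $\eta:\mathbb R\to\mathbb C$ be $K$-chord-arc with $W(\eta)<\infty$. There is $\varphi\in\mathcal H$ with $\mathcal D(\varphi)\le C_KW(\eta)$ for which every subarc of $\eta$ is a $d_\varphi$-geodesic.*

*Proof.* Constants may depend on $K$. We may assume that $\eta$ is not a line. Again put $\delta=\operatorname{dist}(\cdot,\eta)$, and write $\langle\cdot,\cdot\rangle$ for the Euclidean inner product.

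**Step 1: a slowly varying majorant.** Identify $p=(s,r)$ in the upper half-plane with the interval $[s-r,s+r]$. This defines $\beta(p)$ and $e(p)$, with $1/K\le|e(p)|\le1$. Let $\mathbf h$ be the hyperbolic distance and $dm=r^{-2}ds\,dr$ the hyperbolic area. Set
$$b(p):=\min\Big\{1,\ \Big(\int\beta(p')^3e^{-\frac32\mathbf h(p,p')}dm(p')\Big)^{1/3}\Big\}>0.$$
Then
$$b(p)\le e^{\mathbf h(p,p')/2}\,b(p'),\qquad\beta\lesssim b,\qquad\int b^3dm\lesssim W(\eta).\tag{4.5}$$
The first bound is the triangle inequality. The second holds because $\beta\le1$ and $\beta(s,r)\lesssim\beta(s',r')$ whenever $|s'-s|\le r$ and $2r\le r'\le3r$. The third follows from Lemma 2.3(1), since $e^{-3\mathbf h/2}$ is integrable.

Write $b=b(s,r)$ and $e=e(s,r)$. For $T\ge1$, (4.5) gives $\int_{s-Tr}^{s+Tr}|\eta'-e|^2\lesssim_Tb^2r$. Also, $1-\langle\eta',e\rangle=\frac12|\eta'-e|^2+\frac12\beta(s,r)^2$. Thus for $|t-s|\le Tr$,
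$$|\eta(t)-\eta(s)-(t-s)e|\lesssim_Tbr,\qquad|t-s-\langle\eta(t)-\eta(s),e\rangle|\lesssim_Tb^2r.\tag{4.6}$$
Likewise, $|e(p')-e|\lesssim_Tb$ whenever $\mathbf h(p',(s,r))\le T$.

**Step 2: boxes.** Let $\Lambda$ be a large constant. For $z\notin\eta$, choose a nearest point $\eta(s)$ and define $r$ by
$$\Lambda\,r\,b(s,r)=\delta(z).$$
There is a unique solution. Indeed, by (4.5), multiplying $r$ by $\lambda>1$ multiplies the left side by a factor in $[\lambda^{1/2},\lambda^{3/2}]$. Put $p_z=(s,r)$, $b=b(p_z)$ and $e=e(p_z)$. Let $n$ be a unit normal to $e$, and set
$$R_z:=\{y:\ |y-z|\le r,\ |\langle y-z,n\rangle|\le\delta(z)/4\}.$$
We claim that for $\Lambda$ large enough,
$$|\delta(y)-\delta(z)|\le\delta(z)/2,\qquad y\in R_z.\tag{4.7}$$

This is clear if $\delta(z)\ge2r$. Otherwise, consider the line $\mathcal L=\eta(s)+\mathbb Re$. For $y\in R_z$, the points of $\eta$ and of $\mathcal L$ nearest to $y$ lie within $6r$ of $\eta(s)$. So (4.6), with $T=6K$, gives
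$$|\delta(y)-\operatorname{dist}(y,\mathcal L)|\le Cbr=C\delta(z)/\Lambda\le\delta(z)/8.$$
The distances from $y$ and $z$ to $\mathcal L$ differ by at most $\delta(z)/4$, and (4.7) follows. We now fix $\Lambda$. Note that $\delta(z)\le\Lambda r$.

Let $y\in R_z$ and $p_y=(s',r')$. The chord-arc property gives $|s'-s|\lesssim r$. By (4.5) and (4.7), $r'b(s',r')\asymp rb(s',r)$, so $r'\asymp r$. Thus $\mathbf h(p_y,p_z)\lesssim1$.

Define an approximate arclength coordinate by $U(z):=s+\langle z-\eta(s),e\rangle$. For $y\in R_z$,
$$U(y)-U(z)-\langle y-z,e\rangle=\big[s'-s-\langle\eta(s')-\eta(s),e\rangle\big]+\langle y-\eta(s'),e(p_y)-e\rangle.$$
By Step 1, therefore,
$$|U(y)-U(z)|\le|\langle y-z,e\rangle|+C_1b^2r.\tag{4.8}$$

**Step 3: the barrier.** For $p=(s,r)$ with $r\in2^{\mathbb Z}$ and $s\in r\mathbb Z$, set
$$\psi_p(y):=b(p)^2\min\Big\{1,\ \frac{\delta(y)}{r\,b(p)},\ \Big(\Lambda+2-\frac{|y-\eta(s)|}r\Big)_+\Big\},\qquad\psi:=\sup_p\psi_p.$$
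The second entry of the minimum is active on a set of area $\lesssim b(p)r^2$, where $|\nabla\psi_p|\le b(p)/r$. The third entry contributes $O(b(p)^4)$ to the energy. Hence $\mathcal D(\psi_p)\lesssim b(p)^3$, and by (4.5),
$$\sum_p\mathcal D(\psi_p)\lesssim\sum_pb(p)^3\lesssim W(\eta).$$
Finite maxima of the $\psi_p$ therefore converge to $\psi$ uniformly and weakly in $\mathcal H$. So $\psi$ is bounded and continuous, and $\mathcal D(\psi)\lesssim W(\eta)$. For $A>0$, the metric $d_{A\psi}$ is, up to a constant factor, the classical metric with length element $e^{A\psi}|dz|$.

Clearly $\psi\ge0$, and $\psi=0$ on $\eta$. For $y\notin\eta$ with $p_y=(s',r')$, choose a dyadic $p=(s,r)$ with $r'\le r<2r'$ and $|s-s'|\le r$. This gives $\psi(y)\gtrsim b(p_y)^2$. Consequently, in the notation of Step 2,
$$\psi\ge c\,b^2\quad\text{on }R_z.\tag{4.9}$$

**Step 4: excursions give no gain.** Consider a path in $R_z$ from $z$ to $y\in\partial R_z$, of Euclidean length $\ell$. By (4.9), its $e^{A\psi}$-length is at least $\ell+Acb^2\ell$.

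If $|y-z|=r$, this is at least $|\langle y-z,e\rangle|+Acb^2r$. Otherwise $|\langle y-z,n\rangle|=\delta(z)/4$, so $\ell-|\langle y-z,e\rangle|\ge\delta(z)^2/(32\ell)$. The weighted length then exceeds $|\langle y-z,e\rangle|$ by at least
$$\frac{\delta(z)^2}{32\ell}+Acb^2\ell\ge\sqrt{Ac/8}\;\Lambda\,b^2r.$$
Fix $A=A(K)$ so large that the excess is at least $C_1b^2r$ in both cases. By (4.8), the weighted length is then at least $|U(y)-U(z)|$.

Now take any rectifiable path from $z$ to $y$ that avoids $\eta$. Cut it when it first reaches $\partial R_z$, restart from the new point, and continue. Each complete piece has length at least a constant times the minimum of $\delta$ on the path, so there are finitely many pieces. For the last piece, which may be incomplete, we use (4.8), whose error is $\lesssim\delta(y)$ by (4.7). The total weighted length is thus at least
$$|U(y)-U(z)|-C\delta(y).$$
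As $z\to\eta(t)$, the chord-arc property gives $U(z)\to t$. Hence an excursion off $\eta$ from $\eta(t)$ to $\eta(t')$ has weighted length at least $|t-t'|$.

**Step 5: conclusion.** Let $P$ be a unit-speed path from $\eta(t_0)$ to $\eta(t_1)$, with $t_0<t_1$. On the closed set of times when $P\in\eta$, the function $\eta^{-1}\circ P$ is Lipschitz. Extend it affinely across the excursions. The extension is continuous, so it takes every value in $[t_0,t_1]$.

Thus $\eta[t_0,t_1]$ is covered by $P\cap\eta$ and the subarcs of $\eta$ spanned by the excursions. The length of $P\cap\eta$ is at most the time $P$ spends on $\eta$. Together with Step 4, this shows that the weighted length of $P$ is at least $t_1-t_0$. That is the weighted length of $\eta[t_0,t_1]$, so $\varphi=A\psi$ has the required properties. ∎

### 4.4 Proofs of the remaining results

*Proof of Theorem 1.3.* Item (2) is Proposition 4.2. With Lemma 2.3(2), it shows that $W(\eta)<\infty$ implies $I(\eta)<\infty$.

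For item (1), let $\varphi$ attain $I(\eta)\le M$. Take $\psi$ as in (4.1), and $t>0$ so small that $\mathcal D(\varphi+t\psi)<M+1$. Choose $\varphi_k\in\mathcal S$ converging in norm to $\varphi+t\psi$, and $\eta_k\in\Gamma(d_{\varphi_k})$. By (4.1) and Lemma 2.2(1), $\eta_k\to\eta$.

By Propositions 2.4(3) and 4.1, for large $k$ the arcs $\eta_k$ are $C_M$-chord-arc, with $W(\eta_k)\le C_M\mathcal D(\varphi_k)$. Rescale their parameter intervals to $[0,1]$, which does not change the integral defining $W$. Their unit tangents are then bounded in $W^{1/3,3}(0,1)$, which embeds compactly in $L^3(0,1)$. Along a subsequence, the lengths converge, and the tangents converge almost everywhere to a function of modulus one.

The limiting curve is a constant-speed, $C_M$-chord-arc parameterization of $\eta$. Fatou's lemma gives $W(\eta)\le C_M\mathcal D(\varphi+t\psi)$. Let $t\to0$. ∎

*Proof of Corollary 1.4.* Suppose $\max|\operatorname{Im}\eta|\ge v$ and $I(\eta)\le1$. Then $\eta$ has length $L\lesssim1$, and comparison with its chord gives $\beta([0,L])L\ge v$. By Lemma 2.3(1) and Theorem 1.3(1), $v^3\lesssim W(\eta)\lesssim I(\eta)$. Thus $I\ge cv^3$ on the closed set $\{\max|\operatorname{Im}\eta|\ge v\}$.

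Conversely, let $\chi$ be a smooth bump supported in $(0,1)$, with maximum one. The graph of $2v\chi$ over $\mathbb R$ is chord-arc with a universal constant, and has $W\lesssim v^3$. By Theorem 1.3(2), its part over $[0,1]$ has $I\le Cv^3$. This arc lies in the open set $\{\max|\operatorname{Im}\eta|>v\}$. Theorem 1.2 gives both bounds. ∎

## A Limits of geodesic metrics

*Proof of Lemma 2.2.* Fix $L>0$ large. Since $D$ is proper, there is $R>|x|$ with $D(x,\partial B_R)>3L$. For large $k$, paths from $x$ of $D_k$-length at most $2L$ stay in $B_R$. Put $\varepsilon_k=\sup_{B_R\times B_R}|D_k-D|$.

(1) Constant-speed $D_k$-geodesics $P_k$ from $x$ to $y$ satisfy
$$\big|D(P_k(s),P_k(t))-|t-s|D(x,y)\big|\le2\varepsilon_k.$$
They are therefore equicontinuous. By the Arzelà–Ascoli theorem a subsequence converges uniformly, and the limit is a $D$-geodesic. In particular, $D\in\mathfrak D$.

(2) Since $f$ is bounded, optimal paths for the weighted metrics have unweighted length at most $L$, if $L$ is large enough. Take an optimal path for one of $e^f\cdot D_k$ and $e^f\cdot D$. Cut it into $m$ pieces of equal unweighted length, and replace each piece by a geodesic of the other unweighted metric.

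For large $k$, all pieces stay in $B_R$. Each replacement adds at most $\varepsilon_k$ to the unweighted length, and all pieces have $D$-diameter at most $L/m+2\varepsilon_k$. By uniform continuity of $f$ on $(B_R,D)$, the weighted length increases by at most $o(1)$ as $k\to\infty$ and then $m\to\infty$. This gives both inequalities. ∎

## B Oscillation and extension of curves

*Proof of Lemma 2.3.* Write $f=\eta'$.

(1) Jensen's inequality gives
$$\beta(J)^3\le|J|^{-2}\iint_{J\times J}|f(u)-f(v)|^3\,du\,dv\le W(\eta|_J).$$
Integrate the first inequality over $J=[s,t]$ against $(t-s)^{-2}ds\,dt$. Since $\iint_{s<u,\,t>v}(t-s)^{-4}ds\,dt\lesssim(v-u)^{-2}$ for $u<v$, the result is $\lesssim W(\eta)$.

Conversely, for Lebesgue points $s<t=s+\ell$, telescoping the means gives
$$|f(s)-f(t)|\lesssim\sum_{k\ge0}\Big(\beta([s,s+2^{-k}\ell])+\beta([t-2^{-k}\ell,t])\Big).$$
In $L^3(\ell^{-2}ds\,d\ell)$, each of the two terms with index $k$ has norm at most $2^{-k/3}$ times that of $\beta$. Minkowski's inequality gives the other bound.

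(2) Suppose a curve on a compact interval has $W<\infty$. By (1), $\beta(J)\to0$ uniformly as $|J|\to0$, so the curve is $2$-chord-arc on all short intervals. If it is injective on a compact subinterval, it is therefore injective on a neighbourhood of that subinterval.

Extend $f$ from $[0,L]$ to $[-L,2L]$ by even reflections. This keeps $W$ finite, so the extended curve is simple on some $[-a,L+a]$. By Fubini's theorem, choose $s_0\in(-a,0)$ and $s_1\in(L,L+a)$ with $|f(s_j)|=1$ and
$$\int\frac{|f(t)-f(s_j)|^3}{|t-s_j|^2}\,dt<\infty.$$
Redefine $f$ to be $f(s_0)$ to the left of $s_0$ and $f(s_1)$ to the right of $s_1$. The displayed bound shows that $W$ remains finite on bounded intervals. We obtain a simple arc that contains $\eta$ and ends in two straight segments.

An arc does not separate the sphere. So we can continue the two ends in turn by disjoint smooth curves that avoid the arc and eventually follow the negative and positive real axes. The resulting curve $\tilde\eta$ has $\tilde\eta'=1$ outside a bounded interval, and $W(\tilde\eta)<\infty$.

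It remains to check the chord-arc condition. It holds on short intervals as above, and on long intervals because $\tilde\eta(t)-t$ is bounded. On the remaining intervals it follows from injectivity and compactness. ∎

## References

[AHP26] O. Abuzaid, V. O. Healey, E. Peltola. Multiradial Schramm–Loewner evolution: infinite-time large deviations and transience. arXiv:2604.13387.

[AP25] O. Abuzaid, E. Peltola. Large deviations of SLE₀₊ variants in the capacity parameterization. arXiv:2503.02795.

[Bis20] C. J. Bishop. Weil–Petersson curves, conformal energies, β-numbers, and minimal surfaces. Preprint, 2020.

[CHW26] M. Chen, C. Huang, H. Wu. Multi-time Loewner energy: rate function for large deviation. arXiv:2602.20642.

[DDDF20] J. Ding, J. Dubédat, A. Dunlap, H. Falconet. Tightness of Liouville first passage percolation for γ∈(0,2). *Publ. Math. IHÉS* 132, 2020.

[DEP25] B. Dembin, D. Elboim, R. Peled. Minimal surfaces in strongly correlated random environments. Preprint, 2025.

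[DFG+20] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun. Weak LQG metrics and Liouville first passage percolation. *Probab. Theory Related Fields* 178, 2020.

[DG20] J. Ding, E. Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. *Comm. Math. Phys.* 374, 2020.

[Dor85] J. R. Dorronsoro. Mean oscillation and Besov spaces. *Canad. Math. Bull.* 28, 1985.

[DS90] G. David, S. Semmes. Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings. In *Analysis and Partial Differential Equations*, Dekker, 1990.

[DZ98] A. Dembo, O. Zeitouni. *Large Deviations Techniques and Applications*, 2nd ed. Springer, 1998.

[FG22] Z. Fan, S. Goswami. Roughness of geodesics in Liouville quantum gravity. Preprint, 2022.

[GM21a] E. Gwynne, J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for γ∈(0,2). *Invent. Math.* 223, 2021.

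[GM21b] E. Gwynne, J. Miller. Conformal covariance of the Liouville quantum gravity metric for γ∈(0,2). *Ann. Inst. Henri Poincaré Probab. Stat.* 57, 2021.

[Gus23] V. Guskov. A large deviation principle for the Schramm–Loewner evolution in the uniform topology. arXiv:2209.00673.

[Kav25] K. Kavvadias. Continuity in ξ and ξ→∞ tightness of the LQG metric. arXiv:2509.15544.

[LRV22] H. Lacoin, R. Rhodes, V. Vargas. The semiclassical limit of Liouville conformal field theory. *Ann. Fac. Sci. Toulouse Math.* 31, 2022.

[MQ20] J. Miller, W. Qian. The geodesics in Liouville quantum gravity are not Schramm–Loewner evolutions. *Probab. Theory Related Fields* 177, 2020.

[OPW25] F. Otto, M. Palmieri, C. Wagner. On minimizing curves in a Brownian potential. arXiv:2503.12471.

[Pis86] G. Pisier. Probabilistic methods in the geometry of Banach spaces. In *Lecture Notes in Math.* 1206, Springer, 1986.

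[PW24] E. Peltola, Y. Wang. Large deviations of multichordal SLE₀₊, real rational functions, and zeta-regularized determinants of Laplacians. *J. Eur. Math. Soc.* 26, 2024.

[VW20] F. Viklund, Y. Wang. Interplay between Loewner and Dirichlet energies via conformal welding and flow-lines. *Geom. Funct. Anal.* 30, 2020.

[Wan19a] Y. Wang. The energy of a deterministic Loewner chain: reversibility and interpretation via SLE₀₊. *J. Eur. Math. Soc.* 21, 2019.

[Wan19b] Y. Wang. Equivalent descriptions of the Loewner energy. *Invent. Math.* 218, 2019.

[WM23] H. Wei, K. Matsuzaki. Parametrization of the p-Weil–Petersson curves: holomorphic dependence. *J. Geom. Anal.* 33, 2023.
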